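\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{corl}[thml]{Corollary}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}\newcommand{\p}{\mathbb P}
\newcommand{\CX}{\mathcal X}\newcommand{\CZ}{\mathcal Z}\newcommand{\CV}{\mathcal V}\newcommand{\CL}{\mathcal L}
\newcommand{\CA}{\mathcal A}\newcommand{\CK}{\mathcal K}\newcommand{\CN}{\mathcal N}\newcommand{\CS}{\mathcal S}\newcommand{\CD}{\mathcal D}
\newcommand{\ft}{\mathfrak t}\newcommand{\fh}{\mathfrak h}
\newcommand{\ee}{\mathsf e}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\im}{im}
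\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\str}{str}

\begin{document}
\title[Genus 0 enumerative mirror symmetry]{On genus 0 enumerative mirror symmetry for moduli spaces of parabolic Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant quantum connections of moduli spaces of parabolic Higgs $\SL_r$- and $\PGL_r$-bundles are exchanged by the modular transformation $\tau\mapsto-1/\tau$. This holds in every rank and on the whole cohomology: each endoscopic summand on the $\SL_r$ side is sent to a twisted sector on the $\PGL_r$ side. The curve has genus $g\geq2$ and carries full flags at $N\geq2$ points, with $N$ even if $r$ is even.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
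\subsection{Quantum connections}
Let $C$ be a smooth projective complex curve of genus $g\geq 2$ with marked points $p_1,\dots,p_N$. Fix a rank $r\geq2$, and assume throughout that
\[N\geq2,\qquad N(r-1)\ \text{is even}.\]
Let $\check M$ be the moduli space of stable parabolic Higgs $\SL_r$-bundles with full flags and nilpotent residues, for small generic weights. The group $\Gamma=\Jac(C)[r]$ acts on it, and $\hat M=[\check M/\Gamma]$ is the dual $\PGL_r$-space. The torus $T=\BC^*$ scales Higgs fields. We have decompositions
\[H_T^*(\check M)=\bigoplus_{\kappa\colon\Gamma\to\BC^*}\check V_\kappa,\qquad
H^*_{T,\mathrm{CR}}(\hat M)=\bigoplus_{\gamma\in\Gamma}\hat V_\gamma,\qquad \hat V_\gamma=H_T^*(\check M^\gamma)^\Gamma,\]
into isotypic summands and twisted sectors. Quantum multiplication by divisors preserves both.

The divisors are the theta class $\Theta$ and the classes $\lambda_v=\sum v_{p,i}\,\mathrm c_1(\CL_{p,i})$. Here $\CL_{p,i}$ are the graded lines of the flags, and
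\[v\in\ft:=\{v\in\BC^{N\times r}\mid \textstyle\sum_iv_{p,i}=0\text{ for all }p\}.\]
Put $\ee(x)=e^{2\pi ix}$ and $q=\ee(\tau)$. A curve class $\beta$ is counted with the weight $q^\beta=\ee(\beta\cdot(\tau\Theta+\lambda_z))$. The quantum connection is
\[\nabla=\frac1{2\pi i}\big(\hbar\,d-t\,d\log\vartheta\big)+(\Theta\,\star)\,d\tau+(\lambda_{dz}\,\star).\]
Here $t$ is the equivariant parameter, and $\vartheta=\prod(1-q^n\ee(z_{p,i}-z_{p,j}))$ is the product over positive real affine roots. The $\vartheta$-term conjugates the usual connection by the scalar $\vartheta^{t/\hbar}$. We write $\check\nabla$ and $\hat\nabla$ for the connections of $\check M$ and $\hat M$, and set
\[S(\tau,z)=(-1/\tau,\,z/\tau).\]

\begin{thml}\label{A}
Let $\kappa$ and $\gamma$ correspond under the Weil pairing. The connections $\check\nabla$ on $\check V_\kappa$ and $\hat\nabla$ on $\hat V_\gamma$ converge and extend meromorphically to $\{\operatorname{Im}\tau>0\}\times\ft$. For a suitable equivariant lift of $\Theta$ on each of the two summands,
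\[\Psi\circ S^*\check\nabla\circ\Psi^{-1}=\hat\nabla,\qquad
\Psi=\exp\Big(\frac{-\hbar\Lambda}{2\pi i\tau}\Big)\,\ee\Big(\frac{-x(z)}\tau\Big)\,\tau^H\,\Phi .\]
Here $\Phi\colon\check V_\kappa\to\hat V_\gamma$ is a constant $\BC[t]$-linear isomorphism. The operators $H,\Lambda$ belong to an $\mathfrak{sl}_2$-triple $(L,H,\Lambda)$ which splits the perverse filtration, and the $x(v)$ are commuting nilpotent operators, linear in $v\in\ft$.
\end{thml}

Changing the lift adds a constant multiple of $t$ to $\Theta$. It plays the role of the constants added to the genus 1 series in \cite{N1}.

Let $\mathsf A=\nabla-\frac{\hbar}{2\pi i}d$. This is an operator-valued 1-form, whose value on a divisor $D$ is $D\,\star$ plus the scalar coming from $\vartheta$. Setting $\hbar=0$ gives the following.

\begin{corl}\label{B}
The forms $S^*\check{\mathsf A}$ and $\hat{\mathsf A}$ are conjugate. In particular, $S$ exchanges the spectra of quantum multiplication by divisors. It also exchanges the symmetric tensors $\str(\mathsf A(D_1)\cdots\mathsf A(D_n))$ for all $n$.
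\end{corl}

Up to the scalar normalisations above, these supertraces are the genus 1 invariants of a fixed pointed elliptic curve with $n$ divisor insertions.

\subsection{Closed formulas}
Theorem \ref{A} comes from a formula in which the two sides differ only by a theta characteristic. Let $K_{\xi,\eta}(z,u\,|\,\tau)$ be the Kronecker function of Section \ref{resum}. Let $\Delta$ be the finite set of linear forms on $\ft$ of Section \ref{family}. Put
\[\ell=2g-2+N,\qquad G(\tau)=-\frac1{24}-q\frac{d}{dq}\log\prod_{k\geq1}(1-q^k).\]

\begin{thml}\label{C}
Let $\gamma$ have order $m$, and identify $\check V_\kappa$ with $\hat V_\gamma$ by $\Phi$. There are constant operators $\Omega_{\omega,\sigma}$, the same on both sides, such that
\begin{align*}
\mathsf A(\lambda_v)&=2\pi i[L,x(v)]+\sum_{\omega\in\Delta}\sum_{\sigma\in\BZ/m}\omega(v)\,K_{\xi,\eta}(\omega(z),x_\omega\,|\,\tau)\,\Omega_{\omega,\sigma},\\
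\mathsf A(\Theta)&=L+\frac1{2\pi i}\sum_{\omega\in\Delta}\sum_{\sigma\in\BZ/m}\partial_uK_{\xi,\eta}(\omega(z),x_\omega\,|\,\tau)\,\Omega_{\omega,\sigma}+J(\tau).
\end{align*}
Here $x_\omega=\ad x(v_\omega)$ for any $v_\omega$ with $\omega(v_\omega)=1$. The characteristic $(\xi,\eta)$ is $(0,\sigma/m)$ for $\check M$ and $(\sigma/m,0)$ for $\hat M$. The operator $J$ does not depend on $z$, and its trace divided by the rank is
\[t\,r^2\ell\,\big(mG(m\tau)-G(\tau)\big)\ \text{ for }\check M,\qquad t\,r^2\ell\,\big(m^{-1}G(\tau/m)-G(\tau)\big)\ \text{ for }\hat M.\]
\end{thml}

The traces are logarithmic derivatives of the eta products that occur in the genus 1 invariants of \cite{N2}.

\subsection{Earlier work}
Hausel and Thaddeus \cite{HT} conjectured that dual moduli spaces of Higgs bundles have the same stringy Hodge numbers. This was proved in \cite{GWZ,MS}, and for parabolic bundles in \cite{GO,SWW,Sh}.

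Starting from the S-duality of \cite{KW}, Nesterov \cite{N1} conjectured an enumerative version in genus 1. In \cite{N2} he established part of it, assuming the invariance of Vafa--Witten invariants under change of polarisation. He also predicted in \cite{N1} that a mirror symmetry should hold in genus 0, and that Yun's global Springer theory \cite{Yun} should enter. Jiang and Tseng \cite{JT} showed that quantum multiplication by divisors is given by Lagrangian correspondences, and gave a conditional criterion for comparing the two sides class by class. Theorem \ref{A} is unconditional, and its comparison mixes all degrees. The action of $S$ on the parameters $z$ is the one expected from \cite{GW}.

\subsection{Methods}
We deform Higgs bundles to connections, following the method of \cite{BMO,MO}. This computes every curve class that pairs non-trivially with some $\lambda_v$. Hecke modifications, acting as in \cite{Yun}, sum these classes into Kronecker functions. The result has the shape of the KZB connection \cite{CEE}.

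Modularity then needs an $\mathfrak{sl}_2$-triple compatible with all these operators. Non-equivariantly, triples of this kind were built from Hecke operators in \cite{HMMS}. We obtain ours from Deligne's splitting \cite{De} of the equivariant perverse filtration. It reduces the comparison of the two sides to perverse sheaves, where the methods of \cite{Ngo,MS} apply.

The classes that pair only with $\Theta$ are not computed directly. Instead we let one marked point move, and prove that flatness determines their contribution up to a scalar. The scalar is read off from a nodal spectral curve.

\subsection{Cases not covered}
The proof uses marked points in an essential way, so it does not treat the non-parabolic spaces of \cite{N2}. We also make no claim about quantum products of two classes of higher degree, or about source curves of higher genus.

\subsection{Notation and conventions}
Cohomology has complex coefficients. The class $t$ is the first Chern class of the character by which $T$ scales Higgs fields. We write $W=(S_r)^N$. Orbifold quantum products are normalised so that the degree 0 term of $D\,\star$ is the cup product.

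\section{Walls}
\subsection{The Hodge family}\label{family}
Let $\fh=\BC\oplus\ft$, and identify $(a,v)\in\fh$ with the divisor $a\Theta+\lambda_v$. Let $\Delta$ be a set of representatives, up to sign, of the following forms on $\ft$:
\begin{itemize}
\item the \emph{Weyl forms} $v_{p,i}-v_{p,j}$;
\item the \emph{Levi forms} $\omega_I=\sum_{(p,i)\in I}v_{p,i}$, where $I$ has exactly $k$ elements over every $p$, for some $0<k<r$.
\end{itemize}
Since $N\geq2$, no two elements of $\Delta$ are proportional. We also read these forms as vectors in $\BZ^{N\times r}$. A \emph{wall} is a pair $\beta=(n,\omega)\in\BZ\times(\pm\Delta)$, viewed as the form $\beta(a,v)=na+\omega(v)$ on $\fh$. For $\zeta\in\ft_\BR$ we write $\beta(\zeta)=\beta(1,\zeta)$. The hyperplanes $\beta(\zeta)=0$ cut $\ft_\BR$ into chambers.

We allow arbitrary real weights $\zeta$ by using filtered bundles. These jump at $\zeta_{p,i}+\BZ$, and $\CL_{p,i}$ is the graded line at $\zeta_{p,i}$. For $\zeta$ in a chamber, let $\CX^\zeta$ be the moduli space of stable filtered bundles with trivial determinant and a traceless logarithmic $\epsilon$-connection, with residue $-s_{p,i}$ on $\CL_{p,i}$. The pair $(\epsilon,s)$ varies in $\fh$, which $T$ scales with weight 1. We normalise $\Theta$ so that $\Theta+\lambda_\zeta$ is the integral over $C$ of the parabolic class $\mathrm c_2(\mathcal End)/2r$.

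We also let $p_1$ move. Let $B\to C\setminus\{p_2,\dots,p_N\}$ be the $\Gamma$-cover induced by multiplication by $r$ on $\Jac(C)$. It is a connected affine curve, so $H^2(B)=0$. From now on $\CX^\zeta$ is a family over $\fh\times B$. Cohomology groups of families over $B$ carry a subscript $B$.

We use the following standard facts \cite{Al,In,Si,Yo}.
\begin{itemize}
\item The family is smooth and has a relative symplectic form of weight 1. Limits under $T$ exist, and the fixed locus is proper over $B$. Hence equivariant cohomology does not change on restricting to a linear subspace of $\fh$.
\item Over $\epsilon=0$ the Hitchin map $\chi$ to the Hitchin base $\CA\to\ft\times B$ is proper and flat, and $\Theta+\lambda_\zeta$ is relatively ample.
\item For $\epsilon\neq0$ the Riemann--Hilbert map takes values in an affine variety. It is injective if $(\epsilon,s)$ lies on no wall.
\end{itemize}
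Moreover, the $\Gamma$-invariant cohomology is generated by the $\lambda_v$ and the K\"unneth components of Chern classes of the universal bundle \cite{HMMS,LL}.

\subsection{Flops}
Let $\zeta,\zeta'$ lie in adjacent chambers separated by $\beta$, with $\beta(\zeta)>0$. Then $\CX^\zeta\dashrightarrow\CX^{\zeta'}$ is an ordinary flop. Its centre is a projective bundle
\[E_\beta=\p(\CV)\to\CZ_\beta\]
lying over $\beta^\perp\subset\fh$, with normal bundle $\CV^\vee(-1)$ twisted by the weight $t$.

For a Levi wall $(n,\omega_I)$, the space $\CZ_\beta$ parametrises pairs of stable objects with index sets $I,I^c$ and degrees $-n,n$. The bundle $\CV$ is the bundle of extensions, of rank $k(r-k)\ell$, as in \cite{Th}. For a Weyl wall, forgetting one step of a flag contracts $E_\beta$. The space $\CZ_\beta$ is then the locus where the residue is scalar on the resulting 2-dimensional piece $\CV$.

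In both cases the rank $d_\beta$ of $\CV$ is even. The universal extension, or the universal flag, shows that a divisor $D$ has degree $\beta(D)$ on a line in $E_\beta$. Let $\iota_\beta$ be pullback to $E_\beta$ followed by pushforward to $\CX^\zeta|_{\beta^\perp}$, and let $\iota_\beta^*$ be its transpose. Then $\iota_\beta^*\iota_\beta=-d_\beta$.

Call a correspondence between two families \emph{isotropic} if all its fibres over $\fh\times B$ are isotropic. Examples are graphs of flops, the correspondences $E_\beta$, and the locus of pairs joined by a tree of rational curves (cf.\ \cite{JT}). Compositions of proper isotropic correspondences are isotropic.

\begin{lemma}\label{spec}
Let $\fh'\subset\fh$ be a linear subspace. Consider $T$-invariant cycles over $\fh'\times B$ with isotropic support, whose relative dimension is that of a Lagrangian. Such a cycle is determined by its very general fibre.
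\end{lemma}
\begin{proof}
A component of the support which does not dominate $\fh'\times B$ has too small a dimension.
\end{proof}

Consequently, the isomorphism $H_T^*(\CX^\zeta)\cong H^*_T(\CX^{\zeta'})$ given by a sequence of flops does not depend on the sequence. We identify all these groups, and write $D^\zeta$ for the cup product with the tautological class $D$ on $\CX^\zeta$. With the same identifications for $\CZ_\beta$, Lemma \ref{spec} shows that $\iota_\beta$ is the same for all chambers adjacent to the positive side of $\beta$. For a Weyl wall, $s_\beta=1+\iota_\beta\iota_\beta^*$ is the Springer action of the reflection. Put
\[\Omega_\beta=t\,\iota_\beta\iota_\beta^*\ \text{ for a Levi wall},\qquad\Omega_\beta=t\,s_\beta\ \text{ for a Weyl wall}.\]

\begin{lemma}\label{cross}
We have $\Omega_{-\beta}=\Omega_\beta$ and $D^{\zeta'}=D^\zeta-\beta(D)\Omega_\beta$.
\end{lemma}
\begin{proof}
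Since $d_\beta$ is even, the flop takes $\iota_\beta$ to $-\iota_{-\beta}$. On the common blow-up, the strict transform of $D$ exceeds $D$ by $\beta(D)$ times the exceptional divisor. So the strict transform acts as $D^\zeta-\beta(D)t\iota_\beta\iota_\beta^*$. For a Levi wall it is the tautological class. For a Weyl wall, two lines $\CL_{p,i},\CL_{p,j}$ exchange the roles of sub and quotient. They differ from their strict transforms by $\pm$ the divisor over $\beta^\perp$, which contributes $-\beta(D)t$.
\end{proof}

\subsection{Translations}
Let $\Pi=\{\mu\in\BZ^{N\times r}\mid\sum\mu_{p,i}=0\}$, and project it to $\ft$ when necessary. Every $\omega\in\Delta$ maps $\Pi$ onto $\BZ$. Relabelling the weights $\zeta$ as $\zeta+\mu$, and tensoring with an $r$-th root which restores the determinant, identifies $\CX^\zeta$ with $\CX^{\zeta+\mu}$. The root exists by the choice of $B$. Composing with flops, we obtain commuting operators $X^\mu$, well defined up to $\Gamma$, such that
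\begin{equation}\label{trans}
\Ad(X^\mu)\,\Omega_{(n,\omega)}=\Omega_{(n+\omega(\mu),\omega)},\qquad\Ad(X^\mu)\,(a,v)^\zeta=(a,v-a\mu)^{\zeta-\mu}.
\end{equation}
Over $\epsilon=0$ and a general $s$, the operator $X^\mu$ is a translation of the Hitchin fibres. Up to an overall sign and the root, it is translation by the divisor with multiplicities $\mu_{p,i}$ at the points of the spectral curve over the marked points.

For a Levi form $\omega=\omega_I$, let $\fh_\omega=\{\epsilon=\omega(s)=0\}$. Let $Z_\omega\subset\CA|_{\fh_\omega}$ be the locus of spectral curves which split according to $I$ and $I^c$.

\begin{lemma}\label{comp}
The classes of the irreducible components of $\chi^{-1}(Z_\omega)$ are linear combinations of the classes $\iota_{(n,\omega)}(1)$, $n\in\BZ$.
\end{lemma}
\begin{proof}
All components dominate $Z_\omega$ by flatness. The general spectral curve consists of two smooth curves meeting in $d_\beta$ nodes. So the components $Y_1,\dots,Y_{d_\beta}$ correspond to consecutive bidegrees of line bundles. Over a general point of $\fh_\omega$, only the walls $(n,\omega)$ change the moduli space. Crossing the next one removes $Y_1=E_\beta$ and adds a component at the other end. The flop identifies the class of each remaining $Y_j$ with that of its strict transform, up to a multiple of $[Y_1]$. After $j-1$ crossings, $Y_j$ is itself the centre of the next flop.
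\end{proof}

\subsection{Fixed loci}\label{fixed}
Let $\gamma\in\Gamma$ have order $m$, and let $\pi\colon\tilde C\to C$ be the associated $\BZ/m$-cover. Objects fixed by $\gamma$ are pushforwards of objects of rank $r/m$ on $\tilde C$. Each index $(p,i)$ then belongs to one of the $m$ points over $p$. This defines a \emph{colouring} $c\in(\BZ/m)^{N\times r}$, which takes each value $r/m$ times over every $p$. Thus
\[\CX^\gamma=\Big(\coprod_c\tilde\CX^c\Big)\Big/(\BZ/m),\]
where $\tilde\CX^c$ is a moduli space on $\tilde C$ with $mN$ marked points and a fixed norm of the determinant. The Galois group adds constants to $c$, and we consider colourings modulo constants. The group $W$ permutes them transitively. We obtain $\hat V_\gamma=\bigoplus_cV^c$.

Everything above applies to $\tilde\CX^c$, taken modulo $\Gamma$. It applies equally to its \emph{Levi families}. These parametrise tuples of stable objects on $\tilde C$, called blocks, with prescribed index sets and degrees, and with the norm of the total determinant fixed.

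Over $\CZ_\beta^\gamma$, the bundle $\CV$ splits into eigenbundles $\CV_j$. For a Levi wall there are $m$ of them, all of the even rank $d_\beta/m$. For a Weyl wall there is one if the two colours agree, and there are two lines otherwise. Passing from one $\p(\CV_j)$ to another changes the colouring by $\sigma\omega$ for some $\sigma\in\BZ/m$. On $\hat V_\gamma$ we define operators $\Omega_\beta^\sigma$ as follows.
\begin{itemize}
\item For a Levi wall, $\Omega^\sigma_\beta$ is $t$ times the sum of those correspondences $\p(\CV_j)\times_{\CZ^\gamma_\beta}\p(\CV_{j'})$ which change the colouring by $\sigma\omega$. Equivalently, $\Omega^\sigma_\beta=t\,\tilde\iota_\beta\,\sigma_I\,\tilde\iota_\beta^*$. Here $\tilde\iota_\beta$ is the map for $\tilde C$, and $\sigma_I$ is the Galois action on the first block.
\item For a Weyl wall, $\Omega_\beta^\sigma$ is $t\,s_\beta$ on the colourings which $s_\beta$ changes by $\sigma\omega$, and zero on the others.
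\end{itemize}
These operators satisfy (\ref{trans}). Lemma \ref{cross}, applied on $\tilde C$, gives
\begin{equation}\label{cross2}
\Omega_{-\beta}^{-\sigma}=\Omega_\beta^\sigma,\qquad D^{\zeta'}=D^\zeta-\beta(D)\Omega^0_\beta.
\end{equation}

The colours record the eigenvalues of $\gamma$ on the lines $\CL_{p,i}$. These eigenvalues determine the fractional parts of the degrees of the $\CL_{p,i}$ on a two-pointed orbifold curve. We choose the generator of the Galois group so that a curve of class $k\beta$ changes the colouring by $mk\,\omega$.

\section{Curves on walls}
\begin{prop}\label{gw}
Let $D=(a,v)$. On $\check V_{\kappa,B}$ and on $\hat V_{\gamma,B}$, respectively,
\begin{align*}
\check{\mathsf A}(D)&=D^\zeta+\sum_{\beta(\zeta)>0}\beta(D)\sum_{k\in\BZ_{>0}}q^{k\beta}\,\Omega_\beta+a\,\check I(q),\\
\hat{\mathsf A}(D)&=D^\zeta+\sum_{\beta(\zeta)>0}\beta(D)\sum_{k\in\frac1m\BZ_{>0}}q^{k\beta}\,\Omega^{mk}_\beta+a\,\hat I(q).
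\end{align*}
The operators $\check I$ and $\hat I$ are formal series in $q^{1/m}$ which commute with all $X^\mu$. Their coefficients are $t$ times correspondences over $\CA$, given by reduced virtual classes.
\end{prop}
\begin{proof}
We compute two-point classes on the total space $\CX$. They restrict to those of the central fibre. A two-pointed genus 0 orbifold curve lifts to a rational curve in $\CX$, so the first two steps apply to both sides.

\emph{Step 1: evaluation maps are proper.} Use Simpson's compactification \cite{Si} of $\CX$ over $B$. It is the quotient by $T$ of the complement of $(\text{nilpotent cone})\times0$ in $\CX\times\BC$. Its boundary divisor is nef. Indeed, the coordinates on $\BC$ and $\fh$ are sections of its line bundle, and on their common zero locus the Hitchin invariants generate a power of it. So every component of a limit of curves in $\CX$ has degree 0 on the boundary. If the limit meets $\CX$, it therefore lies in $\CX$.

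\emph{Step 2: supports.} By the Riemann--Hilbert correspondence, compact curves exist only over the hyperplanes $\beta^\perp$ and $\{\epsilon=0\}$. The two-point class has dimension $\dim\CX-1$, or $\dim\CX^\gamma-1$ in a twisted sector, and its support is isotropic. Hence it is a sum of cycles over these hyperplanes, and Lemma \ref{spec} applies to each.

Over a very general point of $\{\epsilon=0\}$, the spectral curves are integral and smooth over the marked points. So the $\lambda_v$ are numerically trivial on the Hitchin fibres. These classes make up $I(q)$. Over such a point flops and translations are isomorphisms, so $I(q)$ commutes with $X^\mu$. On the symplectic fibres the equivariant virtual class is $t$ times the reduced class, and the latter is deformation invariant \cite{BMO,MO}.

Over a very general point of $\beta^\perp$, crossing other walls changes nothing, so we may assume that $\zeta$ is adjacent to $\beta$. There the non-trivial fibres of the Riemann--Hilbert map are exactly the fibres of $E_\beta\to\CZ_\beta$. Indeed, the only ambiguity in recovering an object from its semisimplified monodromy is an extension class or a flag.

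\emph{Step 3: the local computation.} It remains to treat the bundle $\CV^\vee(-1)$ on $\p(\CV)$, for a single $\BZ/m$-module $\CV$. The normal directions of $\CZ^\gamma_\beta$ in $\CZ_\beta$ give non-trivial flat orbifold bundles, which have no cohomology. By dimension, the class in degree $k$ is a combination of the cycles $\p(\CV_j)\times\p(\CV_{j'})$ allowed by the fractional part of $k$. We find the coefficients by localisation for a maximal torus of $\mathrm{GL}(\CV)$ containing $\gamma$, with the markings constrained to fixed points $y,y'$.

At each fixed point, $\CV^\vee(-1)$ contains an invariant line of weight zero. So a graph with two adjacent edges contributes zero. If $y\neq y'$, only the single edge from $y$ to $y'$ remains. By Serre duality, $H^1(\CV^\vee(-1))$ is dual to the space of sections of $\CV(1)$ vanishing at both markings. These sections are exactly the moving deformations left after inserting $y$ and $y'$. The coefficient is therefore $(-1)^b/k$, where $b$ is the dimension of this space.

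If all eigenspaces have even dimension, then $b$ is even and we can choose $y\neq y'$. This gives $1/k$, and covers the untwisted case as well. If $\CV$ is a sum of two distinct characters, then $b=2\lfloor k\rfloor$ for $y\neq y'$, and we get $1/k$ again.

In the last case we also need $y=y'$, with $k\in\BZ$. Both markings then lie on a contracted component attached to a single untwisted edge. Let $w$ be the tangent weight at $y$. Compare with the untwisted one-point invariant, which equals $1/k^2$. We lose the insertion $w$, divide by the node-smoothing weight $w/k$, and multiply by the Euler class $-w^2$ of the non-invariant tangent directions. The coefficient is $-1/k$.

By the divisor equation, the factor $k\beta(D)$ cancels $1/k$. A cycle over $\beta^\perp$ acts as $t$ times the fibrewise correspondence. For a Levi wall this gives the stated terms. For a Weyl wall it gives them with $\Omega_\beta-t$ and $\Omega^0_\beta-t$ in place of $\Omega_\beta$ and $\Omega_\beta^0$. The $\vartheta$-term supplies the difference.
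\end{proof}

\section{Endoscopy}
\subsection{Transfer}
Put $\nu=r^2\ell/m$ and $\delta=(m-1)\nu/2$. Our parity assumption implies that $m$ divides $\delta$. On $\CA$ consider the $T$-equivariant complexes
\[\check\CK=(R\chi_*\BC_{\CX})_\kappa,\qquad\hat\CK=(R\chi_*\BC_{\CX^\gamma})^\Gamma[-2\delta],\]
where the families are restricted to $\epsilon=0$. They define the perverse filtrations $P$ on $\check V_{\kappa,B}$ and $\hat V_{\gamma,B}$. We centre $P$ at $0$ for the relative hard Lefschetz theorem. An operator has \emph{$P$-degree $\leq j$} if it maps $P_i$ to $P_{i+j}$.

Both complexes are locally acyclic over $\ft\times B$, since the families are smooth and $\chi$ is proper. So the support of every simple summand dominates $\ft\times B$. Also, restriction to a hyperplane in $\ft$ commutes with perverse cohomology up to a shift. In particular, all the operators $\Omega$ and $I(q)$ preserve $P$.

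Over a general $s$, our family is a $W$-cover of an open subset of a moduli space of $K_C(\sum p_i)$-twisted Higgs bundles with integral spectral curves. There the support theorem \cite{Ngo}, \cite[Section 2]{MS} says that every simple summand of $\check\CK$ or $\hat\CK$ has as its support a component of the image of $\CX^\gamma$. These components are the varieties $\CA^c=\chi(\tilde\CX^c)$. They are disjoint over such $s$, because an integral spectral curve determines its lift to $\tilde C$ up to the Galois action. It follows that $\hat I$ preserves colourings.

\begin{prop}\label{transfer}
There is a $W$-equivariant isomorphism $\Phi$ between the perverse cohomology sheaves of $\check\CK$ and $\hat\CK$ with the following properties.
\begin{enumerate}
\item It commutes with the Lefschetz maps induced by $\Theta$.
\item The operator $X^\mu$ acts trivially on the perverse cohomology of $\hat\CK$. On the part of the perverse cohomology of $\check\CK$ supported on $\CA^c$, it acts by $\ee(c\cdot\mu/m)$, up to a root of unity independent of $c$.
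\item Write $X^\mu=X_s^\mu\,\ee(x(\mu))$ with $X_s^\mu$ semisimple and $x(\mu)$ nilpotent. Then $\Phi$ identifies the classes defined by $x(\mu)$ in $\Ext^1({}^p\mathcal H^i,{}^p\mathcal H^{i-1})$.
\end{enumerate}
\end{prop}
\begin{proof}
Morphisms and first extension groups between intersection complexes with the same support inject into those over a dense open subset. So we may work at a general point of $\CA^c$, as in \cite{MS}.

The spectral curve $\Sigma$ is the image of a smooth spectral curve $\tilde\Sigma$ over $\tilde C$. The curve $\tilde\Sigma$ meets each of its Galois conjugates transversally in $\nu$ points, so $\Sigma$ has $\delta$ nodes. Each node identifies points over $\tilde C$ which differ by some $\sigma\neq0$, and we call $\pm\sigma$ its type.

The compactified Jacobian of $\Sigma$ is normalised by a $(\p^1)^\delta$-bundle over a component of $\Pic(\tilde\Sigma)$. Passing to the normalisation raises the degree by $\delta$. Taking the $\kappa$-part amounts to taking coefficients in a rank one local system, with monodromy $\ee(\pm\sigma/m)\neq1$ around a node of type $\pm\sigma$. With such coefficients, a nodal rational curve has cohomology only in degree 2. Hence integration over $(\p^1)^\delta$ identifies $\check\CK$ with the $\kappa$-part of the direct image of a family of torsors under $\mathrm{Prym}(\tilde\Sigma/C)$, shifted by $2\delta$.

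These torsors have $m$ components, permuted transitively by $\Gamma$ through the Weil pairing with $\gamma$ \cite[Section 1]{MS}. The components are indexed by those of a fibre of the norm $\Pic^\delta(\tilde C)\to\Pic^\delta(C)$. This fibre is constant along the rational base, and the marked points trivialise it along $B$. The Galois generator permutes its components by adding $\delta$, hence trivially. So there is a Galois-invariant locally constant function of character $\kappa$ on the torsors, independent of the ordering of the residues. Dividing by it identifies the $\kappa$-part with the $\Gamma$-invariant part. The latter is the cohomology of the neutral component of the Prym variety, and so is the stalk of $\hat\CK$. This defines $\Phi$.

The class $\Theta$ pulls back to the theta class of $\Pic(\tilde\Sigma)$ plus hyperplane classes of the factors $\p^1$. The latter act by zero on the $\kappa$-part, which gives (1).

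Translations commute with the construction. Translation by the divisor $\mu$ moves the components by $\pm c\cdot\mu$ plus a constant, and acts trivially on the cohomology of the neutral component. This gives (2), and fixes our sign convention for the Weil pairing. On both sides, the extension class in (3) is contraction with the normal function of the same divisor on $\tilde\Sigma$.
\end{proof}

So $x(\mu)$ has $P$-degree $\leq-1$. It depends linearly on the projection of $\mu$ to $\ft$, and we extend it to $\ft$. The eigenspaces of the $X_s^\mu$ decompose $\check V_{\kappa,B}$ according to colourings.

\subsection{Wall operators}
\begin{prop}\label{levi}
For $\beta=(0,\omega)$, the map $\Phi$ identifies $\gr^P\Omega_\beta$ with $\sum_\sigma\gr^P\Omega^\sigma_\beta$.
\end{prop}
\begin{proof}
For a Weyl form this is the $W$-equivariance of $\Phi$. Let $\omega=\omega_I$, and restrict to $\fh_\omega$. We have to compare the idempotents
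\[-d_\beta^{-1}\,\iota_\beta\iota_\beta^*\qquad\text{and}\qquad-d_\beta^{-1}\sum_\sigma\tilde\iota_\beta\,\sigma_I\,\tilde\iota_\beta^*.\]
Their images are the perverse cohomology of the $\kappa$-part of $\CZ_\beta$ and of the invariant part of $\CZ_\beta^\gamma$. Both vanish if $m\nmid k$.

If $m\mid k$, the proof of Proposition \ref{transfer} applies to the two blocks. Indeed, each block has degree 0, and its number of nodes is divisible by $m$. So both images are sums of intersection complexes supported on the components of the locus $Z$ of curves $\pi(\tilde\Sigma_I)\cup\pi(\tilde\Sigma_{I^c})$. In both, the lowest local system is the trivial one of rank 1, equivariantly for the stabiliser $W_I\subset W$ of $I$.

Let $\mathcal P$ be the sum of all simple summands with these supports, and take a general point of $Z$. It has $m$ lifts $\sigma\tilde\Sigma_I\cup\tilde\Sigma_{I^c}$ modulo the Galois group. At each lift the reducible locus has codimension $d_\beta/m-1$, which is the dimension of the affine part of the Picard group. By Ng\^o's freeness theorem and the dimension bound \cite[Sections 7.3, 7.4]{Ngo}, the stalk of $\mathcal P$ is a free module over the homology of the abelian part, generated in a single degree. Its lowest piece is spanned by the classes of the components of the fibres. By Lemma \ref{comp} and the triviality of $X^\mu$ in Proposition \ref{transfer}(2), the lowest piece has rank one for each lift.

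A loop in the Prym variety extends to nearby fibres, and so acts on perverse cohomology near our point. This action commutes with $\Phi$, because it does so generically. It commutes with both idempotents, because the centres of the flops are invariant. By freeness, it suffices to compare the idempotents on the lowest piece.

Over an open subset of $Z/W_I$, the $m$ lifts form a connected cyclic cover. So the lowest piece is a sum of $m$ distinct characters. Both idempotents are $W_I$-equivariant and have the trivial character as their image. Hence they agree.
\end{proof}

\subsection{The remaining classes}
Put $\mathsf E(q)=\sum_{k,l\geq1}l\,q^{kl}=G(\tau)+1/24$.

\begin{prop}\label{trace}
On the summand of any colouring, the traces of $\check I$ and $\hat I$ divided by the rank are
\[t\,r^2\ell\,\big(m\mathsf E(q^m)-\mathsf E(q)\big)\qquad\text{and}\qquad t\,r^2\ell\,\big(m^{-1}\mathsf E(q^{1/m})-\mathsf E(q)\big).\]
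\end{prop}
\begin{proof}
We show that $I/t$ acts by these scalars on perverse cohomology. This can be checked at a general point of $\CA^c$.

Near the nodal fibre, the moduli space has a $\BZ^\delta$-cover in which the rational curves form products of $\delta$ infinite chains, one for each node. Near finite subchains, the cover is the resolution of a product of type $A$ surface singularities and a smooth germ. By the equivariant Darboux theorem this product is symplectic. So the reduced class is a sum over the nodes. The element $\gamma$ acts on the surface of a node of type $\pm\sigma$ through its Hamiltonian torus, by $\ee(\pm\sigma/m)$.

On one surface, a deformation which is equivariant for this torus reduces the computation to Step 3 of Proposition \ref{gw} with $d_\beta=2$. The contributing classes are the multiples $k\rho$ of subchains $\rho$. If $\rho$ has length $l$, then $\Theta\cdot k\rho=kl$.

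In the untwisted case, $k\rho$ contributes $l\,q^{kl}[\rho\times\rho]$. The sum of $[\rho\times\rho]$ over all subchains of length $l$ acts on the second homology of the chain as $U^l+U^{-l}-2$, where $U$ is the shift. On the $\kappa$-part, $U=\ee(\pm\sigma/m)$. So a node contributes
\[\sum_{k,l\geq1}l\,q^{kl}\big(\ee(l\sigma/m)+\ee(-l\sigma/m)-2\big).\]

In the twisted sector, the terms with $y\neq y'$ are translations of the abelian fibres of $\CX^\gamma$. They act trivially on cohomology. Every fixed point is an end of two subchains of length $l$. So a node contributes
\[\sum_{l\geq1}l\,\Big(\sum_{k\in\sigma/m+\BZ}q^{kl}+\sum_{k\in-\sigma/m+\BZ}q^{kl}-2\sum_{k\in\BZ}q^{kl}\Big),\qquad k>0.\]
Summing over nodes means applying $\frac\nu2\sum_{\sigma\neq0}$, which gives the stated series.
\end{proof}

\section{Modularity}
\subsection{Resummation}\label{resum}
For $\xi,\eta\in\mathbb Q/\BZ$, with $\xi$ represented in $(0,1]$, define
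\[F_{\xi,\eta}(z,u\,|\,\tau)=\sum_{n\in\BZ}\ee(n(u+\eta))\,\frac{\ee(\xi(z+n\tau))}{1-\ee(z+n\tau)}.\]
The sum converges for small $u$ with $\operatorname{Im}u<0$, and extends meromorphically. For general $u$ it is the unique function of $z$ with simple poles on $\BZ+\tau\BZ$, residue $-1/2\pi i$ at $0$, and multipliers $\ee(\xi)$ and $\ee(-u-\eta)$ under $z\mapsto z+1$ and $z\mapsto z+\tau$. Comparing these data gives
\begin{equation}\label{kron}
F_{\xi,\eta}(z/\tau,u/\tau\,|-1/\tau)=\tau\,\ee(zu/\tau)\,F_{\eta,-\xi}(z,u\,|\,\tau).
\end{equation}
Put $K_{\xi,\eta}=F_{\xi,\eta}+1/(2\pi iu)$ if $\xi\equiv\eta\equiv0$, and $K_{\xi,\eta}=F_{\xi,\eta}$ otherwise. This function is regular at $u=0$.

By (\ref{trans}) and Proposition \ref{transfer}(2), there are operators $\Omega_{\omega,\sigma}$ on each side such that
\[\Omega_{(n,\omega)}=\sum_\sigma\ee(n(x_\omega+\sigma/m))\,\Omega_{\omega,\sigma}\ \text{ on }\check V_{\kappa,B},\qquad
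\Omega^\sigma_{(n,\omega)}=\ee(nx_\omega)\,\Omega_{\omega,\sigma}\ \text{ on }\hat V_{\gamma,B}.\]
On both sides $\Omega_{\omega,\sigma}$ changes colourings by $\sigma\omega$, and commutes with $x(v)$ if $\omega(v)=0$. By Proposition \ref{levi}, the map $\Phi$ identifies the operators $\gr^P\Omega_{\omega,\sigma}$.

For a function $\varphi(u)$ and a divisor $D=(a,v)$, we write
\[\CD_D\varphi\cdot\Omega_{\omega,\sigma}=\Big(\omega(v)\varphi+\frac a{2\pi i}\varphi'\Big)(x_\omega)\,\Omega_{\omega,\sigma}.\]
Let $(\xi,\eta)$ be as in Theorem \ref{C}, and let $n_0$ be the least integer with $n_0+\omega(\zeta)>0$. Put $\varphi^\zeta_{\omega,\sigma}=0$ if $\xi\not\equiv0$. Otherwise put
\[\varphi^\zeta_{\omega,\sigma}(u)=\frac{\ee(n_0(u+\eta))}{\ee(u+\eta)-1}-\frac{\delta_{\sigma,0}}{2\pi iu},\]
which is a regularisation of $\sum_{n<n_0}\ee(n(u+\eta))$. Define
\[\rho^\zeta(D)=\sum_{\omega,\sigma}\CD_D\varphi^\zeta_{\omega,\sigma}\cdot\Omega_{\omega,\sigma},\qquad R(D)=D^\zeta+\rho^\zeta(D).\]
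By Lemma \ref{cross} and (\ref{cross2}), the operator $R(D)$ is independent of $\zeta$. It is also independent of the choice of signs in $\Delta$, so it is $W$-equivariant. In Proposition \ref{gw}, sum the geometric series in $k$ and combine the walls with forms $\omega$ and $-\omega$. We obtain
\begin{equation}\label{sum}
\mathsf A(D)=R(D)+\sum_{\omega,\sigma}\CD_DK_{\xi,\eta}(\omega(z),\,\cdot\,|\,\tau)\cdot\Omega_{\omega,\sigma}+a\,I(q).
\end{equation}

Now apply (\ref{trans}). Only the term $1/(2\pi iu)$ fails to be equivariant, so
\begin{equation}\label{shift}
\Ad(X^\mu)R(a,v)=R(a,v-a\mu)-\sum_\omega\CD_{(a,v-a\mu)}\frac{\ee(\omega(\mu)u)-1}{2\pi iu}\cdot\Omega_{\omega,0}.
\end{equation}
The right side is polynomial in $\mu$. Hence $R(D)$ preserves colourings, and (\ref{shift}) holds with $\ee(x(\mu))$ in place of $X^\mu$ for all $\mu\in\ft$. Put $L'=R(1,0)$ and $y(v)=R(0,v)$. Differentiating (\ref{shift}) gives
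\begin{equation}\label{y}
y(v)=2\pi i\,[L',x(v)].
\end{equation}

\subsection{The Lefschetz triple}
\begin{prop}\label{sl2}
On each of $\check V_{\kappa,B}$ and $\hat V_{\gamma,B}$ there is an $\mathfrak{sl}_2$-triple $(L,H,\Lambda)$ with the following properties. It is linear over $H^*(B)[t]$ and preserves colourings, and the eigenspaces of $H$ split $P$. Moreover:
\begin{enumerate}
\item the $\Omega_{\omega,\sigma}$ commute with the triple;
\item $[H,x(v)]=-x(v)$, $[\Lambda,x(v)]=0$ and $y(v)=2\pi i[L,x(v)]$;
\item $w=L'-L$ preserves $P$ and commutes with $x(v)$.
\end{enumerate}
\end{prop}
\begin{proof}
The operator $L'$ has $P$-degree $\leq2$. By (\ref{y}), the operators $y(v)$ and $\lambda_v^\zeta$ have $P$-degree $\leq1$. So $L'$ and $\Theta+\lambda_\zeta$ induce the same operator $L$ on $\gr^P$. By relative hard Lefschetz, $L$ belongs to a triple $(L,H,\Lambda)$.

Choose a splitting of $P$ for each colouring, using the equivariant decomposition theorem. Operators then decompose into weights under $\ad H$, which we indicate by subscripts. In each weight $j\leq1$, the space of operators is $\im\ad L\oplus\ker\ad\Lambda$. So we can correct the splitting, one weight at a time, until
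\[L'=L+w,\qquad[\Lambda,w]=0.\]
This is Deligne's normal form \cite{De}. The weights of $w$ are $\leq0$.

Let $\CN$ be the algebra generated by the $x(v)$ and the $\Omega_{\omega,\sigma}$. We claim that
\begin{equation}\label{rel}
[L',\Omega_{\omega,\sigma}]\in\CN,\qquad(\ad L')^2x(v)\in\CN+\CN\,y(\ft)\,\CN.
\end{equation}
Let $\beta=(n,\omega)$, let $\zeta$ be adjacent to $\beta$, and choose $v$ with $\beta(1,v)=0$. The restriction of the divisor $(1,v)$ to $E_\beta$ is a pullback from $\CZ_\beta$. So $(1,v)^\zeta$ commutes with $\Omega_\beta$ and with $\Omega^\sigma_\beta$. By (\ref{shift}), it equals $\Ad\ee(-x(v))L'$ modulo $\CN$. Conjugating by $\ee(x(v))$ removes the factor $\ee(nx_\omega)$. Varying $n$, we get the first relation. The second follows from the first, from (\ref{y}), and from $[\Theta^\zeta,\lambda_v^\zeta]=0$.

Write $\Omega$ and $x$ for any of the generators of $\CN$. The top weights in (\ref{rel}) give $[L,\Omega_0]=0$ and $(\ad L)^2x_{-1}=0$. So $\Omega_0$ and $x_{-1}$ commute with $\Lambda$. Suppose that $j\geq1$ is minimal such that some $\Omega_{-j}$ or $x_{-1-j}$ is non-zero.

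Take the part of weight $2-j$ in the first relation. Apart from $[L,\Omega_{-j}]$, all its terms are built from $w$, $\Omega_0$ and $x_{-1}$. Hence
\[[L,\Omega_{-j}]\in\im\ad L\cap\ker\ad\Lambda=0.\]
Take the part of weight $3-j$ in the second relation. Apart from $(\ad L)^2x_{-1-j}$, all its terms are built from the same operators and at most one $L$. Hence
\[(\ad L)^2x_{-1-j}\in\im(\ad L)^2\cap\ker(\ad\Lambda)^2=0.\]
But $\ad L$ is injective in weights $\leq-1$, and $(\ad L)^2$ is injective in weights $\leq-2$. This is a contradiction. So $\Omega=\Omega_0$ and $x=x_{-1}$.

It remains to show that $b=2\pi i[w,x(v)]$ vanishes. It commutes with $\Lambda$. Applying $\ad\Lambda$ to $[\Theta^\zeta,\lambda^\zeta_v]=0$ gives
\[[H,\lambda_v^\zeta]=2\pi i\,[\Theta^\zeta,x(v)].\]
The contributions of $\rho^\zeta$ to the two sides are equal, since
\[[H,\rho^\zeta(0,v)]=-\sum_{\omega,\sigma}\omega(v)\,x_\omega\,(\varphi^\zeta_{\omega,\sigma})'(x_\omega)\,\Omega_{\omega,\sigma}=2\pi i\,[\rho^\zeta(1,0),x(v)].\]
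What remains is $[H,y(v)]=y(v)$, that is, $[H,b]=b$. Since $b$ has negative weights, $b=0$.
\end{proof}

The splitting identifies each side with its associated graded, compatibly with $L,H,\Lambda,x,y$ and $\Omega_{\omega,\sigma}$. By Propositions \ref{transfer} and \ref{levi}, the map $\Phi$ becomes an isomorphism $\check V_{\kappa,B}\cong\hat V_{\gamma,B}$ which intertwines all these operators. We use it to identify the two sides.

By tautological generation, $\hat V_\gamma$ is the reduction of $\hat V_{\gamma,B}$ modulo $H^1(B)$. The same holds for $\check V_\kappa$, because the sheaf isomorphism $\Phi$ restricts to the fibres over $B$.

\subsection{The transformation $S$}
Put $J=w+I$. Then (\ref{sum}) reads
\begin{equation}\label{model}
\nabla=\nabla^0+J\,d\tau,\qquad\nabla^0=\frac\hbar{2\pi i}d+\mathsf A^0,
\end{equation}
where $\mathsf A^0$ is the form in Theorem \ref{C} with the term $J$ omitted.

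\begin{prop}\label{S}
With $\Psi$ as in Theorem \ref{A}, we have $\Psi\circ S^*\check\nabla^0\circ\Psi^{-1}=\hat\nabla^0$.
\end{prop}
\begin{proof}
Put $R^0(a,v)=aL+y(v)$. Since $w$ commutes with $x$, formula (\ref{shift}) holds for $R^0$. Conjugation by $\tau^H$ multiplies $L,y,x$ by $\tau^2,\tau,\tau^{-1}$. So (\ref{kron}) gives
\[\Ad(\tau^H)S^*\check{\mathsf A}^0=R^0(D)+\sum_{\omega,\sigma}\CD_D\psi_{\omega,\sigma}\cdot\Omega_{\omega,\sigma},\qquad D=(d\tau,\,dz-z\,d\tau/\tau),\]
where
\[\psi_{\omega,\sigma}=\ee(\omega(z)u/\tau)\,K_{\sigma/m,0}(\omega(z),u\,|\,\tau)-\delta_{\sigma,0}\frac{\ee(\omega(z)u/\tau)-1}{2\pi iu}.\]
Now conjugate by $\ee(x(\mu))$ with $\mu=-z/\tau$. This replaces $D$ by $(d\tau,dz)$ and multiplies $\psi_{\omega,\sigma}$ by $\ee(\omega(\mu)u)$. The second term of $\psi_{\omega,0}$ then cancels the correction in (\ref{shift}), and we obtain $\hat{\mathsf A}^0$.

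Let $f=-\hbar/(2\pi i\tau)$. Differentiating $\ee(-x(z)/\tau)\tau^H$ adds the terms $-2\pi if\,x(dz)+fH\,d\tau$ to the connection. Conjugation by $\exp(f\Lambda)$ fixes $x$ and $\Omega_{\omega,\sigma}$, and acts by
\[y\mapsto y+2\pi if\,x,\qquad L\mapsto L-fH-f^2\Lambda,\qquad H\mapsto H+2f\Lambda.\]
Its derivative adds $-f^2\Lambda\,d\tau$. All the extra terms cancel.
\end{proof}

\section{Rigidity}
\subsection{Generation by walls}
Let $\CZ$ be $\tilde\CX^c$ or one of its Levi families. Let $\ft_\CZ\subset\ft$ be the common kernel of the Levi forms of its blocks. No wall of $\CZ$ vanishes on $\ft_\CZ$. Write $V_B(\CZ)$ for the $\Gamma$-invariant equivariant cohomology of $\CZ$ tensored with $\BC(t)$, and $V(\CZ)$ for its reduction modulo $H^1(B)$.

\begin{lemma}\label{gen}
Assume that some block of $\CZ$ has rank at least 2. Let $\CS\subset V(\CZ)$ be the smallest subspace which contains $\im\iota_\beta$ for all Levi walls $\beta$ of $\CZ$, and is stable under all $\lambda_v^\zeta$ with $v\in\ft_\CZ$. Then $\CS=V(\CZ)$.
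\end{lemma}
\begin{proof}
Let $\CS^\zeta$ be the set of elements of $\CS$ whose cup product with every class, taken in the chamber $\zeta$, lies in $\CS$. We first show that $\CS^\zeta$ is independent of $\zeta$.

Across a Levi wall, the two cup products differ by classes pushed forward from $E_\beta$. By the projective bundle formula these lie in $\CS$. Across a Weyl wall, let $Q$ be the ring of classes pulled back from the common contraction. It acts in the same way in both chambers. By tautological generation, the cohomology ring in either chamber is $Q+\lambda_vQ$, for $v$ with $\omega(v)\neq0$. Since $\CS$ is stable under $\lambda_v^\zeta$ and $\lambda_v^{\zeta'}$, we get $\CS^\zeta=\CS^{\zeta'}$.

Thus $\CS^\zeta$ is stable under all the operators $\lambda_v^{\zeta'}$. It contains $\im\iota_\beta$, as we see by taking $\zeta$ adjacent to $\beta$. Hence $\CS^\zeta=\CS$, and $\CS$ is an ideal.

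By Lemma \ref{comp}, $\CS$ contains $\chi^*[Z_\omega]$. The variety $Z_\omega$ is a cone in a vector space with positive weights. So its class is a non-zero multiple of a power of $t$, and $1\in\CS$.
\end{proof}

\begin{lemma}\label{rigid}
Let $Y$ be an even $H^*(B)(t)$-linear endomorphism of $V_B(\CZ)$ which commutes with all $\lambda_v^\zeta$, $v\in\ft_\CZ$. Let $\bar Y$ be its reduction to $V(\CZ)$. If $\bar Y(1)=0$, then $\bar Y=0$.
\end{lemma}
\begin{proof}
We use descending induction on the number of blocks.

Suppose that all blocks have rank 1. Then $V(\CZ)$ is the exterior algebra on $H^1$ of an abelian variety. Take two indices in the same block, one over $p_1$ and one over $p_2$, and let $\lambda$ be the difference of the first Chern classes of their lines. It has the form $\lambda_v$ with $v\in\ft_\CZ$. Up to a scalar, $\lambda=\sum b_ja_j$, where the $b_j$ form a basis of $H^1(B)$. Since $H_1(B)\to H_1(\tilde C)$ is surjective, the $a_j$ span the classes of degree 1 coming from this block. The $H^1(B)$-component of $[Y,\lambda]=0$ says that $\bar Y$ commutes with all $a_j$. So $\bar Y$ is multiplication by $\bar Y(1)=0$.

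In general, let $\beta=(n,\omega)$ be a Levi wall of $\CZ$. By Lemma \ref{cross}, $Y$ commutes with $\iota_\beta\iota_\beta^*$. So it induces an endomorphism $Y_\beta$ of $V_B(\CZ_\beta)\cong\im\iota_\beta$. If $\omega(v)=0$ and $\zeta$ is adjacent to $\beta$, then $\iota_\beta$ intertwines the operators $\lambda_v^\zeta$ on $\CZ_\beta$ and on $\CZ$. Hence $Y_\beta$ commutes with all divisor operators of $\CZ_\beta$.

If $\omega(v)\neq0$, then $\iota_\beta\iota_\beta^*(\lambda_v^{d_\beta-1})$ is a non-zero multiple of $\iota_\beta(1)$. So $\bar Y_\beta(1)=0$, and $\bar Y_\beta=0$ by induction. The kernel of $\bar Y$ therefore contains $\CS$, and Lemma \ref{gen} finishes the proof.
\end{proof}

Call an even $H^*(B)[t]$-linear operator on $\hat V_{\gamma,B}$ \emph{central} if it preserves $P$ and the colourings, and commutes with all $y(v)$ and $x_\omega^j\Omega_{\omega,\sigma}$. A central operator commutes with $\lambda_v^\zeta=y(v)-\rho^\zeta(0,v)$. The lowest step of $P$ on $V^c$ is $\BC[t]\cdot1$. So, by Lemma \ref{rigid}, \emph{a central operator acts on each $V^c$ by a scalar.}

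\subsection{Proof of Theorems \ref{A} and \ref{C}}
We first prove that $J$ converges on each side. Its coefficients lie in the finite-dimensional space $\mathfrak E$ of $H^*(B)[t]$-linear operators of degree 2 which preserve $P$ and the colourings and commute with $x$. Commutativity of the quantum product gives an identity of power series
\begin{equation}\label{flat}
[J,\mathsf A(\lambda_v)]=-[\mathsf A^0(\Theta),\mathsf A(\lambda_v)].
\end{equation}

The operator $\mathsf A(\lambda_v)$ is a finite combination of the functions $1$ and $\partial_u^jK_{\xi,\eta}(\omega(z),0\,|\,\tau)$. Their coefficients are multiples of $y(v)$ and $x_\omega^j\Omega_{\omega,\sigma}$. For every $\tau$, these functions are linearly independent, as their residues along $\omega(z)\in\BZ+\tau\BZ$ show. Their Taylor coefficients at a general real point $z$ are holomorphic for $|q^{1/m}|<1$. So Cramer's rule applied to (\ref{flat}) shows that the commutators of $J$ with $y(v)$ and $x_\omega^j\Omega_{\omega,\sigma}$ converge on this disc.

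Hence $J=J^\flat+J^{\mathrm{cen}}$, where $J^\flat\in\mathfrak E$ converges and $J^{\mathrm{cen}}$ is a formal series of central operators. On $V^c$ the series $J^{\mathrm{cen}}$ is scalar, and the trace of $J$ converges by Proposition \ref{trace}. So $J$ converges on $\check V_\kappa$ and on $\hat V_\gamma$.

The trace of $w$ on $V^c$ equals that of $L'$. It is a constant multiple of $t$, and it is independent of $c$ by $W$-equivariance. Changing the lift of $\Theta$ adds a constant multiple of $t$ to $J$. By Proposition \ref{trace}, we can therefore choose the lifts so that $J$ has the traces stated in Theorem \ref{C} on every $V^c$. Together with (\ref{model}), this proves Theorem \ref{C}.

By (\ref{flat}), the connections $\nabla^0+J^\flat d\tau$ are flat on both sides. Since $\check J^\flat$ commutes with $x$, Proposition \ref{S} shows that $\Psi$ takes $S^*(\check\nabla^0+\check J^\flat d\tau)$ to $\hat\nabla^0+(\hat J^\flat+Y)\,d\tau$, where
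\[Y=\tau^{-2}\Ad\Big(\exp\Big(\frac{-\hbar\Lambda}{2\pi i\tau}\Big)\tau^H\Big)\check J^\flat(-1/\tau)-\hat J^\flat(\tau).\]
The operator $Y$ is independent of $z$, and preserves $P$ and the colourings. Comparing the two flat connections on the $\PGL_r$ side gives $[Y,\hat{\mathsf A}(\lambda_v)]=0$. By linear independence, $Y$ is central.

It follows that $\Psi\circ S^*\check\nabla\circ\Psi^{-1}-\hat\nabla$ is a scalar multiple of $d\tau$ on each $V^c$. Taking traces, we find that the scalar is
\[t\,r^2\ell\,\Big(\tau^{-2}\big(mG(-m/\tau)-G(-1/\tau)\big)-\big(m^{-1}G(\tau/m)-G(\tau)\big)\Big).\]
This vanishes, because $G(-1/\tau)-\tau^2G(\tau)$ is a constant multiple of $\tau$. Theorem \ref{A} follows. The isomorphism $\Psi$ preserves parity, so Corollary \ref{B} follows as well.\qed

\end{document}
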